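\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\mm}{\mathbf{m}}

\begin{document}

\begin{frontmatter}

\title{Noisy Random Circuit Simulation: Logarithmic Depth Suffices in Every Architecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the output density matrix of a noisy random circuit on $n$ qubits is determined, to mean trace-norm error $\delta$, by its last $O(\log(n/\delta))$ layers. The noise may be any fixed non-unitary qubit channel, including arbitrarily weak amplitude damping, and it may vary between gates. The connectivity is arbitrary, and only the single-qubit gates need to be random. For Haar-random and random Clifford gates this proves a conjecture of Lee et al. It also gives a tensor simulator whose cost is bounded independently of depth. The cost is polynomial on a chain and $\exp O(\sqrt n\log(n/\delta))$ on a square grid, whatever the entangling gates are.
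\end{abstract}

\begin{keyword}
Quantum Circuit; Non-unital Noise; Tensor Network; Holevo Information
\end{keyword}

\end{frontmatter}

{\bf METHOD SUMMARY}

\noindent
{\em Nature of problem:} Computing, with a guaranteed error, the state produced by a deep random circuit with gate-dependent noise.\\
{\em Solution method:} All but logarithmically many layers are discarded, and the rest are contracted exactly.\\
{\em Restrictions:} The guarantee holds with high probability over the random gates. The results are analytical, and no code or benchmark is reported.

\section{Introduction}

Present quantum processors are noisy \cite{preskill}, and classical simulators are used to predict what the noise does to a circuit. The tensor simulator myqcs \cite{myqcs} lets the user attach dephasing, depolarizing or amplitude damping noise to each gate separately. It is benchmarked on chains in which random single-qubit gates alternate with two-qubit gates. Its fastest solver shows little dependence on depth for ten qubits, but no bound on cost or error is given.

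Numerical work suggests that noise keeps such simulations cheap \cite{noh} and suppresses old truncation errors \cite{wei}. Rigorous bond dimension bounds for general noise are known under additional contractivity conditions \cite{shao}. For depolarizing noise the mechanism is understood: any unitary circuit approaches the maximally mixed state in logarithmic depth \cite{abin}. Amplitude damping is different because it can remove entropy, and a specially designed circuit can use it to compute for an exponentially long time \cite{fridge}.

For random circuits with general noise, Mele et al.\ \cite{mele} showed that logarithmically many layers determine any one expectation value. Their bound on the whole state needs linear depth or strong noise. Lee et al.\ \cite{lee} obtained polylogarithmic effective depth on lattices by assuming that conditional mutual information decays, and conjectured that $O(\log n)$ layers suffice. Nelson, Rajakumar and Gullans \cite{nelson} proved loss of memory in trace distance at depth $O(\log^2 n)$ for Clifford circuits with resets and depolarizing noise. They left Haar-random circuits with amplitude damping open.

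The closest results concern sampling. Pu et al.\ \cite{pu} treat strong noise, including damping of at least $0.6$ on a chain. Go et al.\ \cite{go} give a polynomial-time sampler on a chain for every fixed non-unitary channel, provided the two-qubit gates are 2-designs. They also give one on the square grid for damping of at least $0.929$. For general architectures they prove that the measured distribution forgets the input in logarithmic depth when $n|\bt|^2=O(\log n)$, where $\bt$ is the Bloch vector that the noise produces from $I/2$. This condition fails for amplitude damping of any fixed strength.

Here we prove logarithmic effective depth with no condition on $n|\bt|^2$, no noise threshold and no assumption on the geometry. The bound is in trace norm, so it covers all measurements at once. For example, let $\Phi$ be a depth-$d$ circuit of Haar-random gates in any architecture, with amplitude damping of strength $\epsilon$ after each layer. Then any two inputs satisfy
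\begin{equation}
\E\|\Phi(\rho)-\Phi(\rho')\|_1^2\le 6n\Big(1+\frac{\epsilon(1-\epsilon)}{90}\Big)^{-(d-1)} .
\label{eq:intro}
\end{equation}
The proof builds the circuit backwards from its output and shows that each added layer reduces the Holevo information by a constant factor.

\section{Theoretical background}

We write an $n$-qubit circuit with $L$ layers as
\begin{equation}
\Phi=\Lambda_L\circ M_L\circ\cdots\circ\Lambda_1\circ M_1\circ\Lambda_0,
\qquad M_k=\bigotimes_{i=1}^n M_{k,i}.
\label{eq:circuit}
\end{equation}
The $M_{k,i}$ are independent random single-qubit channels, which we call \emph{cells}. They contain the random gates and the noise next to them. The $\Lambda_k$ are arbitrary $n$-qubit channels. They may also be random if they are independent of the cells, since we can then condition on them.

Logarithms are natural, $S$ is the von Neumann entropy, and $D(A\|B)=\tr A(\ln A-\ln B)$. Suppose a finite-dimensional system $Q$ has a state $\omega$ that depends on classical random variables, which may be continuous. We write $\omega_Y=\E[\omega|Y]$ and
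\begin{equation}
I(X:Q|Y)=\E S(\omega_Y)-\E S(\omega_{XY})=\E D(\omega_{XY}\|\omega_Y)\ge0 .
\label{eq:mi}
\end{equation}
The chain rule for this quantity follows by telescoping the entropies.

For a random channel $\Psi$ we use the Holevo information available to a receiver who knows which channel was drawn,
\begin{equation}
\chi(\Psi)=\sup\ \E_\Psi\big[S(\Psi(\E_Z\rho_Z))-\E_Z S(\Psi(\rho_Z))\big].
\end{equation}
The supremum runs over input ensembles $\rho_Z$ that are independent of $\Psi$. For an $n$-qubit output and any fixed channel $\Lambda$, the definition gives
\begin{equation}
\chi(\Psi)\le n\ln2,\qquad \chi(\Psi\circ\Lambda)\le\chi(\Psi).
\label{eq:basic}
\end{equation}

\subsection{Measurement}

A channel $\Lambda_k$ may contain measurements and gates controlled by their outcomes. The outcomes must be discarded or written into the $n$ qubits before the next layer of cells.

Measurements are also the main tool of the proof. Write a cell as $M^Y$, where the label $Y$ records its random gates. A \emph{refinement} of the cell is a probability law $\nu$ on extended labels $X=(Y,K)$, with the given marginal on $Y$, together with completely positive maps $M^X$ such that
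\begin{equation}
\E_\nu[M^X|Y]=M^Y .
\end{equation}
A refinement is a measurement. On input $\rho$, its outcome $X$ has density $\tr M^X(\rho)$ with respect to $\nu$, and the state left behind is proportional to $M^X(\rho)$. Forgetting $K$ gives back the cell.

In a \emph{test}, the qubit starts in any joint state $\tau$ with a finite auxiliary system. We apply the measurement to the qubit, and then any channel $\Gamma$ to both systems, which produces an output $Q$. The law of $Y$ is the same in every test, because $M^Y$ preserves the trace.

\begin{definition}
A cell has \emph{coefficient} $\eta$ if the following two conditions hold.
\begin{enumerate}
\item Its average $R=\E M^Y$ is a reset, that is, $R(\rho)$ is the same for all states $\rho$.
\item It has a refinement for which $I(Y:Q)\le\eta\,I(X:Q)$ in every test.
\end{enumerate}
\end{definition}

This single-qubit property controls a whole layer, with no loss in $n$. The chain-rule step below adapts the classical tensorization of strong data processing inequalities for independent variables \cite{agkn,pw}. Here it is applied to the gate labels.

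\begin{lemma}\label{lem:layer}
Let $M$ be a tensor product of independent cells with coefficient $\eta$, and let $\Psi$ be a random channel independent of $M$. Then $\chi(\Psi\circ M)\le\eta\,\chi(\Psi)$.
\end{lemma}

\begin{proof}
Fix an ensemble $\rho_Z$ and apply the refinement of each cell. Call the outcomes $X=(X_1,\dots,X_n)$ and the labels they contain $Y=(Y_1,\dots,Y_n)$. This produces an ensemble $\rho_{ZX}$ that is independent of $\Psi$. Now fix $\Psi$ and let $Q$ be its output.

Given $Z$ and $Y$, the state of $Q$ is $\Psi(M^Y(\rho_Z))$. Given only $Z$, every qubit has been reset before $\Psi$ acts, so
\begin{equation}
I(Z:Q)=0 .
\label{eq:pad}
\end{equation}

Conditioned on $(Z,X_{<i})$, cell $i$ undergoes a test. The state $\tau$ is the one left by the first $i-1$ measurements, and $\Gamma$ consists of the resets on qubits $j>i$ followed by $\Psi$. In particular, $Y_i$ is independent of $(Z,X_{<i})$.

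It follows that $\omega_{ZY_{<i}Y_i}$ and $\omega_{ZY_{<i}}$ are averages of $\omega_{ZX_{<i}Y_i}$ and $\omega_{ZX_{<i}}$ with the same weights, namely the law of $X_{<i}$ given $(Z,Y_{<i})$. Joint convexity of $D$, followed by the definition of $\eta$, gives
\[
I(Y_i:Q|ZY_{<i})\le I(Y_i:Q|ZX_{<i})\le\eta\,I(X_i:Q|ZX_{<i}).
\]
Summing over $i$ gives $I(Y:Q|Z)\le\eta\,I(X:Q|Z)$. Using Eq.~\eqref{eq:pad} twice,
\[
I(Z:Q|Y)\le I(ZY:Q)=I(Y:Q|Z)\le\eta\,I(X:Q|Z)=\eta\,I(ZX:Q).
\]
The average of the last term over $\Psi$ is at most $\eta\chi(\Psi)$, since $\rho_{ZX}$ is an admissible ensemble. Taking the supremum over $\rho_Z$ proves the claim.
\end{proof}

\subsection{Noise}

Let $P_1,P_2,P_3$ be the Pauli matrices, and let $\bb(H)=(\tr P_aH)_{a=1}^3$ be the Bloch vector of a Hermitian matrix $H$. A qubit channel $\N$ acts on the Bloch vectors of states as $\br\mapsto T\br+\bt$. We measure its strength by
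\begin{equation}
\kappa(\N)=1-|\bt|^2-\tfrac13\tr T^{\mathsf T}T=\E_\psi\big[1-|\bb(\N(\psi))|^2\big],
\label{eq:kappa}
\end{equation}
where $\psi$ is a uniformly random pure state. This is $1-c$ in the notation of Ref.~\cite{mele}. For the three kinds of noise in myqcs it takes the following values.

\begin{center}
\begin{tabular}{llll}
\hline
Noise & Diagonal of $T$ & $|\bt|$ & $\kappa$\\
\hline
Dephasing & $1-2\epsilon,\ 1-2\epsilon,\ 1$ & $0$ & $8\epsilon(1-\epsilon)/3$\\
Depolarizing & $1-\epsilon,\ 1-\epsilon,\ 1-\epsilon$ & $0$ & $\epsilon(2-\epsilon)$\\
Amplitude damping & $\sqrt{1-\epsilon},\ \sqrt{1-\epsilon},\ 1-\epsilon$ & $\epsilon$ & $4\epsilon(1-\epsilon)/3$\\
\hline
\end{tabular}
\end{center}

If $\kappa=0$, then $|T\br+\bt|=1$ for all unit vectors $\br$. This forces $T^{\mathsf T}\bt=0$ and $T^{\mathsf T}T=(1-|\bt|^2)I$. So either $\N$ is a reset to a pure state, or $\bt=0$ and $T$ is orthogonal. In the second case complete positivity makes $\N$ unitary.

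Writing $\U(\rho)=U\rho U^\dagger$, we consider three types of cell.
\begin{itemize}
\item[(A)] $\V\circ\N\circ\U$, where $U$ and $V$ are independent single-qubit 2-designs, such as Haar-random or random Clifford gates.
\item[(B)] $\N'\circ\U\circ\N$, where $U$ is Haar-random and $\N,\N'$ are non-unitary channels.
\item[(C)] A uniformly random gate from $\{I,P_1,P_2,P_3\}$, followed by depolarizing noise of strength $\epsilon$.
\end{itemize}
Each type averages to a reset. For type A we need a comparison of relative entropy with a quadratic form, due to Gao and Rouz\'e \cite{gao}. We include its short proof. For $\sigma>0$ and Hermitian $H$, put
\[
\|H\|_\sigma^2=\int_0^\infty\tr\big[H(\sigma+u)^{-1}H(\sigma+u)^{-1}\big]\,du .
\]

\begin{lemma}[\cite{gao}]\label{lem:quad}
Let $\sigma>0$ be a state. Every state $A$ satisfies $D(A\|\sigma)\le\|A-\sigma\|_\sigma^2$. If $0\le A,B\le c\sigma$ and $\tr A=\tr B$, then $D(A\|B)\ge\|A-B\|_\sigma^2/(2c)$.
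\end{lemma}

\begin{proof}
For positive definite $A,B$ of equal trace, Taylor's formula gives
\[
D(A\|B)=\int_0^1(1-s)\,\|A-B\|^2_{sA+(1-s)B}\,ds .
\]
Inversion reverses the operator order, so $0<\omega\le c\omega'$ implies $\|H\|^2_{\omega'}\le c\|H\|^2_\omega$. The first claim follows from $(1-s)\sigma\le sA+(1-s)\sigma$, and the second from $sA+(1-s)B\le c\sigma$. The first extends to singular $A$ by continuity. For the second, mix $A$ and $B$ with the same small weight of $c\sigma$, which does not increase $D$, and let that weight tend to zero.
\end{proof}

\begin{lemma}\label{lem:A}
A cell of type A has coefficient $(1+\kappa(\N)/120)^{-1}$.
\end{lemma}

\begin{proof}
\emph{Step 1: the refinement.} Let $E_1,\dots,E_4$ be Kraus operators of $\N$, some of which may vanish. For a uniformly random unit vector $z\in\mathbb C^4$, set
\[
E_z=\sum_j\bar z_jE_j,\qquad \N_z(\rho)=4E_z\rho E_z^\dagger .
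\]
Then $\E_z\N_z=\N$. Also $E_z^\dagger E_z\le I$, because $E_z$ is $\bra z\otimes I$ applied to the isometry $\sum_j\ket j\otimes E_j$. We take $Y=(U,V)$, $X=(U,V,z)$ and $M^X=\V\circ\N_z\circ\U$. Since $I(X:Q)=I(Y:Q)+I(X:Q|Y)$, it suffices to prove that in every test
\begin{equation}
I(X:Q|Y)\ge\frac{\kappa}{120}\,I(Y:Q).
\label{eq:goal}
\end{equation}
In the rest of this proof, expectations are over independent $U$, $V$ and $z$.

\emph{Step 2: passing to a quadratic form.} Fix a test. For a linear map $\Xi$ on the qubit, put $\Theta(\Xi)=\Gamma((\Xi\otimes\mathrm{id})(\tau))$. Let $\Delta(\rho)=(\tr\rho)I/2$ and $\sigma=\Theta(\Delta)$. The outcome density $p=\tr\Theta(M^X)$ lies in $[0,4]$. It depends on $U$ and $z$, but not on $V$.

The Choi matrix of a completely positive map $\Xi$ has trace $\tr\Xi(I)$, and the Choi matrix of $\Delta$ is $I/2$. Hence $2(\tr\Xi(I))\Delta-\Xi$ is completely positive. Therefore $\Theta(M^X)\le16\sigma$ and $p\,\Theta(M^Y)\le16\sigma$, and we may restrict $Q$ to the support of $\sigma$. Lemma~\ref{lem:quad} gives
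\begin{align}
I(Y:Q)&=\E D(\Theta(M^Y)\|\sigma)\le\E\|\Theta(M^Y-\Delta)\|_\sigma^2,\label{eq:gain}\\
I(X:Q|Y)&=\E D(\Theta(M^X)\|p\,\Theta(M^Y))\ge\tfrac1{32}\E\|\Theta(M^X-pM^Y)\|_\sigma^2.\label{eq:loss}
\end{align}

\emph{Step 3: averaging over $V$.} On Hermiticity-preserving maps, $\|\Theta(\Xi)\|_\sigma^2$ is a positive semidefinite quadratic form. It is thus a sum of squares of real linear functionals. Each of these can be written as
\[
\ell(\Xi)=\tr\Xi(\xi_0)+\sum_{a=1}^3\tr[P_a\Xi(\xi_a)]
\]
with fixed Hermitian matrices $\xi_a$. The Bloch rotation $W$ of $V$ satisfies $\E W=0$ and $\E W_{ac}W_{a'c'}=\delta_{aa'}\delta_{cc'}/3$. So for $\Xi$ independent of $V$,
\begin{equation}
\E_V\,\ell(\V\circ\Xi)^2=(\tr\Xi(\xi_0))^2+\tfrac13\sum_{a=1}^3|\bb(\Xi(\xi_a))|^2 .
\label{eq:V}
\end{equation}
We use this with $\Xi=(\N_z-p\N)\circ\U$ in Eq.~\eqref{eq:loss}, and with $\Xi=(\N-\Delta)\circ\U$ in Eq.~\eqref{eq:gain}. In the latter case the trace term vanishes.

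Since $\frac1{32}\cdot\frac4{15}=\frac1{120}$, Eq.~\eqref{eq:goal} is reduced to the following claim. For every fixed Hermitian $\xi_*$, with $\xi=U\xi_*U^\dagger$,
\begin{equation}
\E\,|\bb(\N_z(\xi)-p\,\N(\xi))|^2\ge\frac{4\kappa}{15}\,\E\,|\bb(\N(\xi))|^2 .
\label{eq:claim}
\end{equation}

\emph{Step 4: eliminating $p$.} For each $U$, let $\mm$ be the unit vector along $\bb(\N(\xi))$, or a fixed unit vector if this vanishes. Let $\ket\pm$ be the states with Bloch vectors $\pm\mm$, so that $\bra+\N(\xi)\ket-=0$. Every Hermitian $H$ satisfies $|\bb(H)|\ge2|\bra+H\ket-|$. With $C_{ij}=\bra+E_i\xi E_j^\dagger\ket-$ we obtain
\begin{align*}
\E_z|\bb(\N_z(\xi)-p\,\N(\xi))|^2&\ge64\,\E_z|\bra zC\ket z|^2\\
&=\tfrac{64}{20}\big(\tr C^\dagger C+|\tr C|^2\big)\ge\tfrac{16}5\,\beta ,
\end{align*}
where
\[
\beta=\tr C^\dagger C=\tr(F_+\xi F_-\xi),\qquad F_\pm=\N^\dagger(\ket\pm\bra\pm).
\]
Put $G=|\bb(\N(\xi))|^2$. It remains to show that $\E\beta\ge(\kappa/12)\,\E G$.

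\emph{Step 5: averaging over $U$.} We have $F_\pm\ge0$ and $F_++F_-=I$. For a pure state $\psi$ with $\br=\bb(\N(\psi))$,
\begin{equation}
\tr(F_+\psi)\tr(F_-\psi)=\tfrac14\big(1-(\mm\cdot\br)^2\big)\ge\tfrac14\big(1-|\br|^2\big).
\label{eq:pure}
\end{equation}
If $\psi$ is a fixed pure state rotated by $U$, the right side has mean $\kappa/4$.

Suppose first that $\xi=\lambda_1\psi_1+\lambda_2\psi_2$ has eigenvalues with $\lambda_1\lambda_2\le0$. The off-diagonal entries of $F_+$ and $F_-$ are opposite, so
\[
\beta=\sum_{j=1}^2\lambda_j^2\tr(F_+\psi_j)\tr(F_-\psi_j)-2\lambda_1\lambda_2|\bra{\psi_1}F_+\ket{\psi_2}|^2 .
\]
Hence $\E\beta\ge\kappa(\lambda_1^2+\lambda_2^2)/4$. Also $G\le(|\lambda_1|+|\lambda_2|)^2\le2(\lambda_1^2+\lambda_2^2)$. Thus $\E\beta\ge(\kappa/8)\,\E G$.

Otherwise we may change the sign of $\xi_*$ if needed and write $\xi=uI+v\psi$, with fixed $u,v\ge0$. Since $F_+F_-=F_-F_+\ge0$, the cross terms in $\beta$ are nonnegative, and
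\[
\beta\ge u^2\tr(F_+F_-)+v^2\tr(F_+\psi)\tr(F_-\psi).
\]
Let $s=|\mm\cdot\bt|$. As $\tr F_\pm=1\pm\mm\cdot\bt$, one of the two operators, say $F$, has trace $1-s$. Using $\tr F^2\le(\tr F)^2$ and $\kappa\le1-s^2$,
\[
\tr(F_+F_-)=\tr F-\tr F^2\ge s(1-s)\ge\tfrac12s^2(1-s^2)\ge\tfrac12\kappa s^2 .
\]
So $\E\beta\ge\kappa\,\E[u^2s^2/2+v^2/4]$. On the other hand,
\[
\sqrt G=\mm\cdot(2u\bt+v\br)\le2us+v,
\]
and the Cauchy--Schwarz inequality gives $G\le12(u^2s^2/2+v^2/4)$. This proves Eq.~\eqref{eq:claim}.
\end{proof}

For the other two types we split off a reset component, as in Doeblin's method (see Ref.~\cite{hirche} for quantum channels).

\begin{lemma}\label{lem:BC}
Let a cell average to a reset $R$. If $M^y-q_yR$ is completely positive for numbers $q_y\in[0,1]$, the cell has coefficient $1-\bar q$, where $\bar q=\E q_Y$. In particular, type C has coefficient $1-\epsilon$, and type B has a coefficient below $1$ that depends only on $\N$ and $\N'$.
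\end{lemma}

\begin{proof}
The cases $\bar q=0$ and $\bar q=1$ are immediate. Otherwise, let $\mu$ be the law of $Y$, and define the channel $\widetilde M^y=(M^y-q_yR)/(1-q_y)$ whenever $q_y<1$. Draw $K$ from $(1-q_y)\mu(dy)/(1-\bar q)$, so that $\E\widetilde M^K=R$. With probability $1-\bar q$ set $Y=K$, and otherwise draw $Y$ independently from $q_y\mu(dy)/\bar q$.

Then $Y$ has law $\mu$, and $\E[\widetilde M^K|Y]=(1-q_Y)\widetilde M^Y+q_YR=M^Y$. So $M^X=\widetilde M^K$ is a refinement. With $\Theta$ as before and $\sigma=\Theta(R)$, convexity gives
\[
I(Y:Q)\le\E\big[(1-q_Y)D(\Theta(\widetilde M^Y)\|\sigma)\big]=(1-\bar q)\,I(X:Q).
\]
For type C we can take $q_y=\epsilon$.

Now consider type B. If $\N'$ is a reset to a pure state, take $q_U=1$. Assume it is not. The Kraus operators of a non-unitary qubit channel span a space of dimension at least two. This space contains a rank-one matrix, since $\det(xA+yB)=0$ always has a nonzero solution $(x,y)$. Choose $A_1=\ket a\bra b$ in the span for $\N$, and $B_1=\ket c\bra e$ in the span for $\N'$.

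The first span contains some $A_2$ with $A_2\ket{b^\perp}\ne0$, because $\N$ preserves the trace. The second contains some $B_2$ with $\bra{c^\perp}B_2\ne0$, because $\N'$ is not the reset to $\ket c$. Expand $B_1UA_1$, $B_1UA_2$, $B_2UA_1$, $B_2UA_2$ in the basis $\ket c\bra b$, $\ket c\bra{b^\perp}$, $\ket{c^\perp}\bra b$, $\ket{c^\perp}\bra{b^\perp}$. The matrix of coefficients is triangular, with diagonal
\[
\bra eU\ket a,\quad\bra eUA_2\ket{b^\perp},\quad\bra{c^\perp}B_2U\ket a,\quad\bra{c^\perp}B_2UA_2\ket{b^\perp}.
\]
Each entry is a matrix element of $U$ between nonzero vectors, so it is almost surely nonzero. The Kraus operators of the cell then span all $2\times2$ matrices, and its Choi matrix is positive definite. Let $q_U>0$ be its smallest eigenvalue. The Choi matrix of $R$ is at most $I$, so $M^U-q_UR$ is completely positive, and $\bar q>0$.
\end{proof}

We can now state the main result.

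\begin{theorem}\label{thm:main}
Suppose every cell of the circuit~\eqref{eq:circuit} has coefficient at most $\eta$. Then, for arbitrary channels $\Lambda_k$,
\begin{equation}
\chi(\Phi)\le\eta^L\,n\ln2
\qquad\text{and}\qquad
\E\|\Phi(\rho)-\Phi(\rho')\|_1^2\le6n\,\eta^L
\label{eq:main}
\end{equation}
for all states $\rho,\rho'$ independent of the cells. For cells of type A whose noise channels, which may all differ, have strength at least $\kappa$, one can take $\eta=(1+\kappa/120)^{-1}$.
\end{theorem}

\begin{proof}
Start from $\chi(\Lambda_L)\le n\ln2$ and compose on the right with $M_L,\Lambda_{L-1},\dots,M_1,\Lambda_0$ in turn. By Lemma~\ref{lem:layer} each $M_k$ contributes a factor $\eta$, and by Eq.~\eqref{eq:basic} no $\Lambda_k$ increases $\chi$. This gives the first bound.

Now take the ensemble that gives equal weight to $\rho$ and $\rho'$. By Pinsker's inequality, the Holevo quantity of its output is at least $\frac18\|\Phi(\rho)-\Phi(\rho')\|_1^2$. Since $8\ln2<6$, the second bound follows. The value of $\eta$ for type A is Lemma~\ref{lem:A}.
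\end{proof}

A reset to a pure state has $\kappa=0$, but it is covered too. Move $V$ into the following $\Lambda_k$. What remains of the cell is a fixed reset, which has coefficient $0$. Thus any finite list of non-unitary noise channels gives one $\eta<1$ for cells of types A and B.

\section{Computational details}

Two standard families of random circuits have the form~\eqref{eq:circuit}. The first is the benchmark family of myqcs, in which noise acts before each gate. We take its single-qubit gates to be Haar-random and let idle qubits be noisy as well. Each random gate then lies between its own noise and the noise of the next entangling layer, which is a cell of type B. The entangling gates, for example CNOTs, make up the $\Lambda_k$.

The second family is the one used in random circuit sampling.

\begin{corollary}\label{cor:haar}
Let each of $d$ layers apply independent Haar-random gates, or uniformly random Clifford gates, to the pairs of an arbitrary matching and to the unpaired qubits. After each layer let every qubit undergo noise of strength at least $\kappa$. Then for inputs independent of the gates,
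\[
\E\|\Phi(\rho)-\Phi(\rho')\|_1^2\le6n\,(1+\kappa/120)^{-(d-1)} .
\]
\end{corollary}

\begin{proof}
Multiply every gate on both sides by independent random single-qubit gates from the same group. This leaves the law of the circuit unchanged. Each of the $d-1$ noise layers between gate layers becomes a layer of type A cells, and the original gates play the role of the $\Lambda_k$. Apply Theorem~\ref{thm:main}.
\end{proof}

With $\kappa=4\epsilon(1-\epsilon)/3$ this is Eq.~\eqref{eq:intro}. Applied to the final layers of a deeper circuit, it proves the conjecture of Ref.~\cite{lee} for these gate ensembles, and it answers the question on Haar-random circuits in Ref.~\cite{nelson}.

The solver is as follows. Take a circuit of the form~\eqref{eq:circuit} with $d$ layers, a product input, and cells of coefficient at most $\eta\in(0,1)$. For an error $\delta$ and a failure probability $\theta$, both in $(0,1)$, set
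\begin{equation}
L=\left\lceil\frac{\ln(6n/(\delta^2\theta))}{\ln(1/\eta)}\right\rceil .
\label{eq:L}
\end{equation}
If $d\le L$, keep the whole circuit. Otherwise keep the last $L$ layers and run them on $\ket{0^n}$. Call the resulting state $\widetilde\rho$ and the true output $\rho_d$. For the circuits of Corollary~\ref{cor:haar}, keep $L+1$ gate layers instead. The retained layers are contracted by the standard exact method \cite{mpo,markov}.

\begin{theorem}\label{thm:solver}
In any architecture, $\|\rho_d-\widetilde\rho\|_1\le\delta$ with probability at least $1-\theta$.

Suppose also that the qubits form a row of slices with at most $w$ qubits each, and that every $\Lambda_k$ is a product of channels on single qubits or disjoint pairs, each pair lying in one slice or two adjacent ones. Then $\widetilde\rho$ is a matrix product operator over the slices with bond dimension at most $16^{w(L+1)}$. It can be constructed, and sampled exactly in any product basis, with $n\,2^{O(wL)}$ arithmetic operations, whatever the value of $d$.
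\end{theorem}

\begin{proof}
If $d\le L$ there is no error. Otherwise condition on the discarded layers. The state they produce is independent of the retained cells, so Theorem~\ref{thm:main} gives $\E\|\rho_d-\widetilde\rho\|_1^2\le\delta^2\theta$. Markov's inequality gives the first claim.

Linear maps on the operators of one qubit form a space of dimension $16$. Any two-qubit channel is therefore a sum of at most $16$ products of such maps. At most $w(L+1)$ retained channels cross a given cut between slices, and their summation indices form the bond index at that cut. For fixed values of its two bond indices, the tensor of a slice is found by evolving one operator on $w$ qubits. All the tensors thus cost $n\,2^{O(wL)}$ operations.

To sample, compute the successive partial traces from the right. Then sweep from the left, drawing the outcomes of each slice conditioned on the earlier ones. Each step costs $2^{O(wL)}$. The conditional probabilities are nonnegative because $\widetilde\rho$ is a density matrix.
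\end{proof}

On a chain $w=1$, and the cost is polynomial in $n/(\delta\theta)$, with exponent $O(1/\kappa)$ for cells of type A. Polynomial-time sampling on a chain of 2-design gates is due to Go et al.\ \cite{go}. Theorem~\ref{thm:solver} extends it to fixed entangling gates and arbitrary two-qubit channels, with gate-dependent noise, and it returns the whole density matrix.

On a square grid $w=\sqrt n$, and the cost is $\exp O(\kappa^{-1}\sqrt n\log(n/(\delta\theta)))$ for cells of type A. This is subexponential in $n$ at every depth and every fixed noise strength. In all cases the Fuchs--van de Graaf inequality shows that $\|\rho_d-\widetilde\rho\|_1\le\delta$ implies a mixed-state fidelity of at least $1-\delta$.

The number of retained layers has the optimal order for this class of circuits. Take $\Lambda_k=\mathrm{id}$ and cells of type A with any noise from the table, or cells of type C, where $\epsilon\le1/4$. All singular values of $T$ are at least $1-2\epsilon$. The inputs $\ket{0^n}$ and $\ket{1^n}$ therefore give product outputs whose Bloch vectors differ by at least $2(1-2\epsilon)^L$ on every qubit. Measure each qubit along this difference and add the $\pm1$ outcomes. Hoeffding's inequality, at the midpoint of the two means, gives
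\[
\big\|\Phi(\ket{0^n}\bra{0^n})-\Phi(\ket{1^n}\bra{1^n})\big\|_1\ge2-4\exp\big(-n(1-2\epsilon)^{2L}/2\big).
\]
So $\Omega(\epsilon^{-1}\log n)$ layers are needed to forget the input. This matches Eq.~\eqref{eq:L} in both $n$ and $\epsilon$.

\section{Applications}

Simulators often compress the state after every layer. Wei et al.\ \cite{wei} found numerically that noise suppresses the resulting errors. Theorem~\ref{thm:main} bounds their accumulation in trace norm.

\begin{corollary}
Let all cells have coefficient at most $\eta\in(0,1)$. Suppose a simulator starts from the correct state and updates it by $\hat\rho_k=\Lambda_kM_k(\hat\rho_{k-1})+H_k$. Assume each error $H_k$ is Hermitian, traceless, independent of the later cells, and satisfies $\|H_k\|_1\le h$. Then at every depth $d$,
\[
\E\|\hat\rho_d-\rho_d\|_1\le h\left(1+\frac{\ln(2n)}{\ln(1/\eta)}+\frac1{1-\sqrt\eta}\right).
\]
\end{corollary}

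\begin{proof}
The final error is the sum of the $H_k$, each propagated through the remaining $d-k$ layers. Each $H_k$ equals $\|H_k\|_1/2$ times a difference of two states. By Theorem~\ref{thm:main} and contractivity of the trace norm, it contributes at most $h\min\{1,\sqrt{2n}\,\eta^{(d-k)/2}\}$ in expectation. Split the sum at $d-k=\lceil\ln(2n)/\ln(1/\eta)\rceil$.
\end{proof}

The theorem also has a consequence for circuits with no randomness.

\begin{corollary}
Let $\Phi$ consist of $L$ layers of Clifford gates and qubit resets to arbitrary states, each layer followed by depolarizing noise of strength $\epsilon$ on every qubit. Then all states $\rho,\rho'$ satisfy $\|\Phi(\rho)-\Phi(\rho')\|_1^2\le6n(1-\epsilon)^L$.
\end{corollary}

\begin{proof}
Insert a random Pauli gate before each noise channel to form cells of type C. Pauli gates commute with depolarizing noise, are mapped to Pauli gates by Clifford gates, and are absorbed by resets. The modified circuit is therefore $\Phi$ followed by a Pauli operator that does not depend on the input. This leaves the trace distance unchanged, so Theorem~\ref{thm:main} with $\eta=1-\epsilon$ gives the bound.
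\end{proof}

This lowers the memory time $O(\epsilon^{-1}\log n\log(n/\delta))$ of Ref.~\cite{nelson} to $\epsilon^{-1}\ln(6n/\delta^2)$. By the example above, the order $\epsilon^{-1}\log n$ cannot be improved.

\section{Conclusion}

We have shown that non-unitary noise and random single-qubit gates reduce the Holevo information of a circuit by a constant factor per layer, whatever channels act in between. The output state is therefore fixed, up to a small trace-norm error, by logarithmically many layers in every architecture. A tensor simulator can discard all the others.

The result has several limits. The constant $120$ is not optimized, so Eq.~\eqref{eq:L} is an asymptotic guarantee rather than a practical setting. The rate $\kappa$ is also pessimistic for noise close to a pure reset. Corollary~\ref{cor:haar} uses invariance under single-qubit gates, which a general two-qubit 2-design need not have. Finally, we do not obtain a polynomial-time sampler in two dimensions at weak constant noise. We reduce that problem to circuits of logarithmic depth.

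\end{document}
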